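\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\capac}{\mathrm{cap}}
\newcommand{\U}{\mathcal{U}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}

\title{Every Efficiently Computable Positive Number is the Capacity of a Strongly Irreducible $2$-Dimensional Constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is shown that every positive number that can be approximated within $2^{-n}$ in time $O(2^{\kappa n})$, for a certain absolute constant $\kappa>0$, is the capacity of a strongly irreducible $2$-dimensional constraint of finite type. In particular, all positive algebraic numbers occur, as do $\pi$ and $e$. It follows that the capacities of such constraints are given by no formula that can be evaluated in time polynomial in the number of digits. Apart from the value of $\kappa$, the time bound cannot be relaxed without separating $\mathrm{FP}$ from $\#\mathrm{P}$. The constraint is obtained by allowing vacancies in a self-simulating tiling, which computes the entropy of its own vacancies and compensates for it.
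\end{abstract}
\begin{center}
{\bf Index-terms:} Capacity, multidimensional constraints, strong irreducibility, self-simulating tilings.
\end{center}

\section{Introduction.}
Let $\Sigma$ be a finite alphabet, and choose a finite list of finite patterns over $\Sigma$. The set $X$ of arrays $\ZZ^2\to\Sigma$ containing no pattern of the list is a {\em $2$-dimensional constraint of finite type}. For $\Omega\subseteq\ZZ^2$, let $X_\Omega$ be the set of restrictions to $\Omega$ of arrays in $X$. The {\em capacity}, or topological entropy, of $X$ is
$$
\capac(X)=\lim_{N\to\infty}\frac{\log|X_{N\times N}|}{N^2},
$$
where $\log=\log_2$. Familiar examples are the hard-square, non-attacking-kings and read-write-isolated-memory constraints. These share a property that is basic for coding: data written in regions far enough apart do not restrict each other. Formally, $X$ is {\em strongly irreducible} if there is a number, called a {\em gap}, such that whenever the distance between $\Omega$ and $\Omega'$ exceeds it, any two patterns in $X_\Omega$ and $X_{\Omega'}$ occur together in an array of $X$.

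In one dimension, the capacities of strongly irreducible constraints of finite type are the logarithms of Perron numbers~\cite{Lind}. In two dimensions, as Louidor and Marcus~\cite{LM} point out, no formula is known and very few capacities are known exactly. Work has therefore centered on numerical bounds~\cite{CW,LM} and approximation algorithms~\cite{GK,Pavlov}. This leaves the questions of which numbers can occur, and of whether a formula can exist at all.

Without a mixing assumption, Hochman and Meyerovitch~\cite{HM} showed that the capacities are the nonnegative numbers that are computable from above. They also showed that a strongly irreducible constraint has a computable capacity, and left the converse open. Pavlov and Schraudner~\cite{PS} considered block gluing, the weaker property in which $\Omega$ and $\Omega'$ are rectangles. They proved that in two dimensions it makes the capacity computable within $\epsilon$ in time $2^{O(\epsilon^{-2})}$, and they realized a large class of computable numbers by block gluing constraints in dimensions at least $3$. Gangloff and Sablik~\cite{GS} realized all the numbers of~\cite{HM} in two dimensions, with a gap that grows linearly in the size of the rectangles.

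None of these realization theorems provides strong irreducibility. The obstacle is that a strongly irreducible constraint lets any array be overwritten locally. In a typical array, an embedded computation is thus damaged at a positive density of places, and the damage itself carries entropy.

Call a real number $h$ {\em $\lambda$-computable} if a multitape Turing machine, on input $n$, finds in $O(2^{\lambda n})$ steps an integer $p$ with $|h-2^{-n}p|\le2^{-n}$.

\begin{theorem}\label{thm:main}
There is an absolute constant $\kappa>0$ such that every $\kappa$-computable number $h>0$ is the capacity of a strongly irreducible $2$-dimensional constraint of finite type.
\end{theorem}

Stacking independent copies gives the same statement in all higher dimensions. The results of this paper are the following.
\begin{enumerate}
\item We prove Theorem~\ref{thm:main}. It covers every positive number computable in time polynomial in $n$, such as the positive algebraic numbers, the logarithms of algebraic numbers greater than $1$, $\pi$ and $e$.
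\item We deduce that there is a strongly irreducible constraint of finite type whose capacity requires time exponential in the number of digits.
\item We show that if $\mathrm{FP}=\#\mathrm{P}$, then every such capacity is $\lambda$-computable for some $\lambda$. So the form of the time bound in Theorem~\ref{thm:main} cannot be improved without separating these classes.
\end{enumerate}
The theorem is not an exact characterization: $\kappa$ is small, and numbers that are $\lambda$-computable only for larger $\lambda$ are left undecided.

We start from a hierarchical tiling in which a programmable fraction of the tiles carry free information, and obtain strong irreducibility by allowing large square vacancies anywhere. The entropy of the vacancies depends on the patterns around them, and could reward arrays in which the hierarchy is broken. We prevent this by making the pattern counts of a macro-tile independent of the data it processes. We then show that the entropy of the vacancies can be computed so quickly that the tiling can compute it, and adjust its free information accordingly.

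Previous work supplies several ingredients. Placing free symbols at a computed density is the method of~\cite{HM}. Self-simulating tile sets, the patching of holes by redundancy, and the decomposition of errors into islands are due to Durand, Romashchenko and Shen~\cite{DRS}, following G\'acs~\cite{Gacs}. Mi\c{e}kisz~\cite{Miekisz} identified small fluctuations of pattern counts as the condition for stability of non-periodic ground states; see~\cite{MT} for non-periodic order at positive temperature in four dimensions. Carrying a bit together with its complement to hide it is familiar from circuit design~\cite{TV}. The recursion of Section~\ref{sec:mean} is in the spirit of Dobrushin's treatment of polymer models~\cite{Dobrushin} and of correlation-decay algorithms~\cite{GK,Weitz}. Everything needed from these works is proved below.

\section{Framework.}
Distances in $\ZZ^2$ are taken in the maximum norm, and $B(v,R)$ is the closed ball of radius $R$ about $v$. A {\em tile set} is a finite set with a horizontal and a vertical compatibility relation. An array of tiles is {\em valid} if adjacent tiles are compatible.

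An absolute integer constant $A$, divisible by $4$, will be fixed in Section~\ref{sec:tiles}. Put
$$
\alpha=\frac1{20A},\qquad \beta=\frac{\alpha}{24},\qquad \kappa=\frac{\beta}{12A},\qquad K=16.
$$
Fix a $\kappa$-computable $h>0$, an integer $u\ge4h$, and a rational $c\in[h/21,h/20]$. The construction has one further parameter, $r_0=2^{e_0}$. {\em Constants written as $C$ or $O(\cdot)$ may depend on $h$ and its algorithm but not on $r_0$, and all assertions are made for $r_0$ sufficiently large.} Define
$$
e_{k+1}=\lceil(1+\beta)e_k\rceil,\quad r_k=2^{e_k},\quad L_k=r_k^A,\quad N_k=L_0\cdots L_{k-1},\quad D=L_0^{10},
$$
with $N_0=1$. Since $\beta e_k\le e_{k+1}-e_k\le2\beta e_k$, we have
\begin{equation}\label{eq:growth}
L_0N_k^{\beta}\le L_k\le L_0N_k^{2\beta},\qquad N_{k+1}\le L_0N_k^2,\qquad N_{k+1}\le L_k^{1+1/\beta}.
\end{equation}

The construction also depends on integers $a_k$ with $1\le a_k\le L_k^2/2$, called {\em digits}. They are chosen in Section~\ref{sec:digits}. Until then we assume only that an algorithm computes $a_k$ from $r_0$ and $k$ in $O(r_k^2)$ steps, and that
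\begin{equation}\label{eq:cost}
u\theta_0\ge h/2,
\end{equation}
where $(\theta_k)$ is the unique sequence in $[0,1]$ satisfying
$$
\theta_k=(a_k+K\theta_{k+1})/L_k^2 .
$$

\section{Balanced self-simulating tile sets.}\label{sec:tiles}
In this section we construct the underlying hierarchy. In the next proposition, $M_k(\xi)$ is called the {\em macro-tile} of {\em type} $\xi$. An occurrence of it in a valid array is {\em surrounded} if the eight neighboring $L_k\times L_k$ squares are macro-tiles too.

\begin{proposition}\label{prop:tiles}
There are tile sets $T_k$, whose tiles are strings of at most $L_k$ bits, maps $b:T_k\to\{0,1\}$, and injective maps $M_k$ from $T_{k+1}$ to valid $L_k\times L_k$ arrays over $T_k$, with the following properties.
\begin{enumerate}
\item[(a)] Two macro-tiles placed side by side form a valid array iff their types are compatible. Two occurrences of macro-tiles in an array are disjoint or coincide.
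\item[(b)] In a valid array over $T_k$ on $B(v,3L_k-4)$, the site $v$ lies in a surrounded macro-tile.
\item[(c)] A valid array over $T_k$ on the border of a square of side at most $r_k$ has exactly one valid extension to the square.
\item[(d)] Exactly $a_k+Kb(\xi)$ tiles of $M_k(\xi)$ have $b=1$.
\item[(e)] The tiles bordering a surrounded macro-tile are determined by its type $\xi$. The multiset of $3\times3$ arrays centered at its $L_k^2$ sites depends only on $b(\xi)$.
\item[(f)] In time polynomial in $L_k$, using no digit after $a_{k+1}$, one can test membership and compatibility in $T_k$, compute $M_k(\xi)$ with its bordering tiles, and find tiles of $T_{k+1}$ with $b=0$ and with $b=1$.
\end{enumerate}
The algorithm for the digits may itself call the procedures in (f).
\end{proposition}

\begin{proof}
Write $r=r_k$ and $L=L_k$, and put $w=2r+2$, $g=r^{A/4}$ and $m=g^3$, so that $L=gm$. The tiles of $T_{k+1}$ will be Wang tiles: each is determined by four colors, and compatibility means equality of facing colors. One bit of the colors will be $b(\xi)$.

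Suppose we have a system of Boolean constraints, each on at most three variables, with every variable in some constraint. Suppose that its input variables encode four colors, and that it has exactly one solution when they are the colors of a tile of $T_{k+1}$, and none otherwise. We build $T_k$ from this system in three steps, and remove the circularity in a fourth.

\smallskip\noindent{\em Step 1: a balanced circuit.}
We assign a {\em gate} to each vertex of the square grid, with period $g$ in both directions. Each edge carries a {\em value}, which is a string of at most three bits. A gate, taken from a fixed finite list, is a relation on the four values at its vertex. Unused edges are required to carry the empty string.

A {\em bundle of order $i$} consists of $2^i$ parallel straight paths of the same extent, called {\em rails}, indexed by $x\in\{0,1\}^i$. Values pass unchanged along rails. The bundle {\em carries} $s\in\{0,1\}^i$ if rail $x$ has the value $s+x$ for every $x$, with addition modulo $2$. Bundles may cross freely. A bundle may also be {\em linked}, in its coordinate $j$, to a crossing bundle of order $1$. This means that the gate where rails $x$ and $x'$ cross requires their values $z,z'$ to satisfy
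$$
z_j+z'=x_j+x'.
$$
If all coordinates of all bundles take part in links, then each bundle carries a string, and linked coordinates agree.

In each period, give every variable a vertical bundle of order $1$. Give every constraint on $i$ variables a horizontal bundle of order $i$, linked to the bundles of its variables. Rails end in gates that accept any value of the right length, except at the right end of the bundle of a constraint. There each rail passes through a gate replacing its value by the bit that says whether this value satisfies the constraint. At the next vertex, rail $0$ requires that bit to be $1$, and the other rails accept either bit.

Adjacent periods are joined by bundles of order $1$. Place the variables of the left color to the left of those of the right color. For each bit of the right color, a horizontal bundle is linked to its variable and to the corresponding left variable of the next period. For each bit of the top color, a vertical bundle in its own two columns crosses the top of the period. One horizontal bundle near the top joins it to that variable, and another, near the bottom of the period above, joins it to the corresponding bottom variable. Finally, {\em mark} $K$ gates on rail $0$ of the variable $b(\xi)$, away from crossings and ends.

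The assignments satisfying all gates now correspond bijectively to the valid arrays over $T_{k+1}$, with one tile $\xi$ per period. Moreover:
\begin{quote}
$(*)$ The multiset of pairs (gate, its four values) over a period depends only on $b(\xi)$.
\end{quote}
Indeed, the rails of a bundle present every string exactly once, whatever the bundle carries. At a crossing, every pair of strings occurs once. At a link, the gates requiring $z_j+z'=\epsilon$ see every pair with this property once. At the end of a constraint, rail $0$ sees $1$, and the other rails see a fixed number of $1$'s. The only remaining gates are the marked ones and their partners on rail $1$, whose values are determined by $b(\xi)$.

\smallskip\noindent{\em Step 2: hiding the addresses of the gates.}
Enlarge each vertex to an $m\times m$ {\em cell}. The central rows and columns of the cells are the {\em data lines}. The sites at distance more than $w$ from all data lines form square {\em plates}. The sites within $w$ of both a horizontal and a vertical data line form square {\em junctions}. The other sites form {\em corridors}, each made of parallel {\em sticks} of length $2w+1$ perpendicular to its data line. Number the cells of a period by $0\le i<g^2$. In each of the two corridors leaving cell $i$ to the right and upward, the stick at distance $3w+i$ from the center of the cell is {\em pinned}.

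We write a symbol at each site, as follows.
\begin{itemize}
\item A plate site shows its position modulo $L$.
\item A junction site shows the gate and its position within the junction.
\item A corridor site shows the direction of its stick, its position within the stick, and whether the stick is pinned. It does not show its position along the corridor.
\item A site on a data line also shows the value of its edge. The center of a junction shows all four values.
\end{itemize}
Every symbol also shows a bit $b$. It is $1$ at the lexicographically first $a_k$ plate sites of a period, and at the center of a marked gate whose rail has the value $1$. It is $0$ elsewhere. The plates cover more than half of the sites, so this makes sense.

A $2\times2$ array containing a plate symbol is {\em allowed} if it is the array just prescribed at that position; such an array contains no values. A $2\times2$ array without plate symbols is allowed if it occurs in some cell drawn as above with arbitrary pins, an arbitrary gate, and values satisfying that gate.

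These rules force the whole picture. From any symbol, following its stick or junction leads to a plate symbol. A plate symbol determines its plate and the sites bordering it. These determine, except for values, the sticks along the sides of the plate and the junctions at its corners. The far corners of these junctions force a correctly aligned plate across each corridor, and the place of the pinned stick forces that plate to show the correct positions. So in a large square all of whose $2\times2$ subarrays are allowed, the picture is as prescribed outside a margin of width $2m$, and the values satisfy the gates.

\smallskip\noindent{\em Step 3: the tiles.}
Let $T_k$ be the set of $(2r+1)\times(2r+1)$ arrays of symbols all of whose $2\times2$ subarrays are allowed. Two tiles are compatible if they agree on their overlap when one is shifted by one site; the overlaps are the colors. The bit $b$ of a tile is that of its central symbol.

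A type $\xi\in T_{k+1}$ determines the symbols in a period. It also determines those within distance $w$ of the period, since the only values there are on rails that cross its boundary. Let $M_k(\xi)$ be the array of the $(2r+1)\times(2r+1)$ neighborhoods of the sites of the period.

\smallskip\noindent{\em Step 4: self-reference.}
Let $\Pi$ be a program which, given $r_0$, $k$ and four colors, decides whether they are the colors of a tile of $T_k$. As the system of constraints at level $k$, take the usual Cook--Levin tableau of a fixed universal machine running $\Pi$ on $(r_0,k+1,\mbox{colors})$ for $r_k^{A_0}$ steps. It has $O(r_k^{2A_0})$ variables and constraints.

To do its job at level $k$, the program needs $a_k$ and the gates at $O(r_k^2)$ given vertices. The tableau is regular, so each gate can be found from the text of $\Pi$ in time polynomial in $\log L_k$. By Kleene's recursion theorem, $\Pi$, including the algorithm for the digits, may use its own text. A symbol has $O(\log L_k)\le r_k$ bits, and $r_{k+1}\le r_k^2$. Hence there is an absolute $A_0$, independent of $A$, for which $r_k^{A_0}$ steps suffice. Fix $A\ge 8A_0+4$; then the circuit fits into a $g\times g$ period.

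\smallskip\noindent{\em Verification.}
Properties (b), (d), (f) and the first assertions of (a) and (e) follow from the construction; the two tiles in (f) are neighborhoods of plate sites. If two macro-tiles overlap, a corner of the first lies in the second. That corner is a plate site and shows its position, so the two coincide.

For (c), view each tile on the border as an array of symbols centered at its position. The border positions within distance $r$ of any given site form a connected set, because the side of the square is at most $r$. So these arrays agree wherever they overlap, and define one array of symbols on the square enlarged by $r$. Each $2\times2$ subarray of it lies in one of the four corner tiles, and so is allowed. Its $(2r+1)\times(2r+1)$ subarrays give a valid extension, and any valid extension consists of these subarrays.

For (e), a $3\times3$ array of tiles is a window of symbols of diameter $w$. A window meeting no data line is determined by its position in the period. A window meeting a data line meets no plate. The multiset of windows of this second kind centered in a given cell depends only on the gate and its four values: the pins are more than $w$ away from the junction and from the boundary of the cell, so moving them only permutes the windows. Now (e) follows from $(*)$.
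\end{proof}

\section{Constraints with vacancies.}
A {\em configuration} is a map $y:\ZZ^2\to T_0\cup\{*\}$ in which adjacent tiles are compatible. The sites with the symbol $*$ are {\em vacancies}, and $V(y)$ is the set of vacancies. Put $b(*)=0$, and let $b(y)$ be the sum of $b$ over all sites. When $y$ and $y'$ differ at finitely many sites, $b(y')-b(y)$ has the obvious meaning. A {\em $D$-square} is a $D\times D$ square of sites.

We now define the constraint $X$. Its alphabet consists of $*$, the tiles of $T_0$ with $b=0$, and $2^u$ labeled copies of each tile with $b=1$. An array belongs to $X$ if, with the labels erased, it is a configuration whose set of vacancies is a union of $D$-squares.

\begin{proposition}\label{prop:SI}
$X$ is a strongly irreducible constraint of finite type.
\end{proposition}
\begin{proof}
The conditions defining $X$ are local. Let $x,x'\in X$, and let $\Omega,\Omega'$ be at distance more than $2D$. Make vacant every $D$-square that avoids $\Omega\cup\Omega'$, or meets $\Omega$ and is vacant in $x$, or meets $\Omega'$ and is vacant in $x'$. Every remaining site is within $D-1$ of exactly one of $\Omega,\Omega'$, and is not vacant in the corresponding array $x$ or $x'$. Give it the symbol of that array. No site taken from $x$ is adjacent to one taken from $x'$. The result lies in $X$, and agrees with $x$ on $\Omega$ and with $x'$ on $\Omega'$.
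\end{proof}

\subsection{Blocks.}
A {\em $k$-block} of a configuration $y$ is an $N_k\times N_k$ square on which $y$ equals $M_0\cdots M_{k-1}(\xi)$ for some $\xi\in T_k$. Its {\em type} is $\xi$ and its {\em bit} is $b(\xi)$. It is {\em surrounded} if the eight neighboring squares are $k$-blocks. Blocks of every level exist, so by compactness there is a configuration without vacancies. We fix one and call it $\tau$.

\begin{lemma}\label{lem:blocks}
\textup{(i)} Two $k$-blocks of $y$ are disjoint or equal. If $B(v,3N_k)$ contains no vacancy, then $v$ lies in a surrounded $k$-block.

\textup{(ii)} Let $N_j\le\ell\le r_jN_j/32$ for some $j$. If all vacancies in $B(v,20\ell)$ lie in $B(v,\ell)$, they can be removed by changing $y$ inside $B(v,8\ell)$. Two configurations that have no vacancies in $B(v,20\ell)$ and agree outside $B(v,9\ell)$ are equal.
\end{lemma}
\begin{proof}
Part (i) follows from Proposition~\ref{prop:tiles}(a),(b) by induction on $k$. In (ii), part (i) shows that the sites at distance between $4\ell$ and $17\ell$ from $v$ lie in $j$-blocks of a single grid. Take a square ring of these blocks that encloses $B(v,4\ell)$ and lies in $B(v,8\ell)$. Its side is at most $r_j$ blocks, so Proposition~\ref{prop:tiles}(c) fills it. For uniqueness, apply the same property to a ring that encloses $B(v,9\ell)$ and lies in $B(v,12\ell)$.
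\end{proof}

A {\em local function of radius $R$} is a real function $\phi$ of the restriction of a configuration to $B(0,R)$. We write $\phi_z$ for its translate to $z$. Suppose $R\le N_j$ and $k>j$. Then the sum of $\phi_z$ over the sites $z$ of a surrounded $k$-block depends only on the bit of the block; call it $\Phi_k^0$ or $\Phi_k^1$ accordingly. For $k=j+1$ this is Proposition~\ref{prop:tiles}(e). For larger $k$ it follows from (d), which gives
\begin{equation}\label{eq:Phi}
\Phi_{k+1}^{i}=L_k^2\Phi_k^0+(a_k+Ki)(\Phi_k^1-\Phi_k^0),\qquad i=0,1.
\end{equation}
Put $\mu_k(\phi,\theta)=\big((1-\theta)\Phi_k^0+\theta\Phi_k^1\big)/N_k^2$. For $\theta\in[0,1]$ this is an average of values of $\phi$, and
\begin{equation}\label{eq:mu}
\mu_{k+1}(\phi,\theta)=\mu_k\big(\phi,(a_k+K\theta)/L_k^2\big).
\end{equation}
When $\phi$ is the bit $b$ at the origin, all this holds for every $k\ge0$, with $\mu_0(b,\theta)=\theta$.

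By (\ref{eq:mu}), the number $\mu(\phi)=\mu_k(\phi,\theta_k)$ does not depend on $k$. By (\ref{eq:Phi}), the difference $\Phi^1_k-\Phi_k^0$ is multiplied by $K$ at each level, so it is $o(N_k^2)$. Hence the averages of $\phi_z(\tau)$ over large squares tend to $\mu(\phi)$. We also note that if $R\ge1$ and $j$ is least with $N_j\ge R$, then (\ref{eq:growth}) gives
\begin{equation}\label{eq:jR}
N_{j+1}^2\le(L_0R)^8.
\end{equation}

\subsection{Islands.}
Let $\ell_0<\ell_1<\cdots$ be the powers of $256$ that are at least $4D$ and lie in one of the intervals $[N_j,r_jN_j/32]$. The $j$th interval contains at least $e_j/10$ powers of $256$. If $N_k\le x<N_{k+1}$, then $\sum_{j<k}e_j=(\log N_k)/A\ge\log(x/L_0)/(2A)$. Discarding the powers below $4D$, we obtain
\begin{equation}\label{eq:scales}
x^\alpha\le 2^{\#\{n\,:\,\ell_n\le x\}}D\qquad(x\ge1).
\end{equation}
In particular, $\ell_n^\alpha\le2^nD^2$.

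An {\em $m$-isolated part} of a set $V$ is a nonempty subset of diameter at most $\ell_m$, at distance more than $40\ell_m$ from the rest of $V$ (which may be empty). An {\em island of rank $n$} is a nonempty union of $D$-squares, of diameter at most $\ell_n$, that has no $m$-isolated part for any $m<n$. Two islands of ranks $m\le n$ are {\em separated} if their distance exceeds $40\ell_m$.

The {\em anchor} of an island is its lexicographically first site. An island of rank $n$ with anchor $v$ is said to be in the {\em slot} $(n,v)$, and its {\em hull} is $B(v,8\ell_n)$.

\begin{lemma}\label{lem:decomp}
A finite union of $D$-squares is, in exactly one way, a union of pairwise separated islands.
\end{lemma}
\begin{proof}
Remove the $0$-isolated parts, then the $1$-isolated parts of what is left, and so on. The parts removed are pairwise separated. A part removed at stage $n$ is more than $40\ell_m$ away from everything else present at a stage $m<n$. So an $m$-isolated part of it would have been removed at stage $m$, and it is therefore an island of rank $n$.

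Conversely, in a separated family, the $m$-isolated parts of the union of the islands of rank at least $m$ are exactly the islands of rank $m$. So the procedure recovers the family.
\end{proof}

Let $\partial S$ be the set of sites of $S$ adjacent to its complement. Below, a {\em description} is a self-delimiting binary string, from which the object can be recovered in time polynomial in $|S|$.

\begin{lemma}\label{lem:islands}
An island $S$ of rank $n$ satisfies $|S|\ge2^nD^2\ge\ell_n^\alpha$. For $1\le x\le\ell_n$, the set $\partial S$ can be covered by at most
$$
\nu(x):=4|S|D^{-1/2}x^{-\alpha/2}
$$
balls of radius $x$. Given its slot, $S$ has a description of at most $|S|/L_0$ bits.
\end{lemma}
\begin{proof}
We claim that $|S\cap B(z,\ell_m/4)|\ge2^mD^2$ for all $z\in S$ and $m\le n$. This is clear for $m=0$. If $m<n$, then $S\cap B(z,\ell_m/2)$ is not $m$-isolated, so there is $z'\in S$ with $\ell_m/2<|z-z'|\le41\ell_m$. The balls of radius $\ell_m/4$ about $z$ and $z'$ are disjoint and lie in $B(z,\ell_{m+1}/4)$. The claim follows by induction.

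Each row and column meets $S$ in intervals of length at least $D$, so $|\partial S|\le4|S|/D$. If $x<\ell_0$, then $x^\alpha\le D$ by (\ref{eq:scales}), and this bound is at most $\nu(x)$. If $\ell_m\le x<\ell_{m+1}$, take a maximal subset of $S$ with pairwise distances greater than $\ell_m/2$. The balls of radius $x$ about its points cover $S$. By the claim and (\ref{eq:scales}), their number is at most $|S|/(2^mD^2)\le2|S|D^{-1}x^{-\alpha}\le\nu(x)$.

For $x=\ell_n,\ell_n/2,\ldots,1$, at most $9\nu(x)$ dyadic squares of side $x$ meet $\partial S$. For each of them, record which of its quarters meet $\partial S$, or, when $x=1$, which of its neighbors lie outside $S$. This determines $S$, and takes $O(|S|D^{-1/2})$ bits.
\end{proof}

An island $S$ of rank $n$ is {\em free} in a configuration $y$ if its distance from $V(y)$ exceeds $40\ell_n$. In that case a {\em filling} of $S$ in $y$ is a configuration $y'$ that equals $y$ outside the hull and has $V(y')=V(y)\cup S$. By Lemma~\ref{lem:blocks}(ii), $y$ is determined by $y'$ and $S$.

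The hull may be far larger than $S$. The next lemma shows that the effect of a filling is nevertheless controlled by $|S|$.

\begin{lemma}\label{lem:fill}
Let $y'$ be a filling of $S$ in $y$.
\begin{enumerate}
\item[\textup{(i)}] Given $y$ and $S$, the filling has a description of at most $|S|/L_0$ bits.
\item[\textup{(ii)}] $b(y')-b(y)\le-\theta_0|S|+|S|/L_0$.
\item[\textup{(iii)}] If $\phi$ is a local function of radius $R\ge1$ with $|\phi|\le1$, then
$$
\Big|\sum_{z}\big(\phi_z(y')-\phi_z(y)\big)\Big|\le C(L_0R)^8|S|.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(n,v)$ be the slot of $S$, let $\ell=\ell_n$, and let $N_J\le\ell\le r_JN_J/32$. Call a $k$-block an {\em orphan} if it lies in no $(k+1)$-block. For $k<J$, let $o_k$ be the number of orphan $k$-blocks of $y'$ that meet $B(v,9\ell)$. By Lemma~\ref{lem:blocks}(i), each of them is within $3N_{k+1}$ of $\partial S$, and $y$ has no such orphans. All other orphan $k$-blocks are common to $y$ and $y'$.

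Cover $\partial S$ by at most $\nu(N_{k+1})$ balls of radius $N_{k+1}$. The orphans counted by $o_k$ are disjoint, and lie in the concentric balls of radius $5N_{k+1}$. Hence $o_k\le121L_k^2\nu(N_k)$. Let $o_J$ be the total number of $J$-blocks of $y$ and of $y'$ that meet the hull. Then $o_J\le r_J^2$, so the same bound holds for $k=J$, because $\nu(N_J)\ge1$. By (\ref{eq:growth}) we have $L_k^3\le L_0^3N_k^{\alpha/4}$, and so
\begin{equation}\label{eq:sum}
\sum_{k\le J}K^kL_k^3\nu(N_k)\le4|S|L_0^{-2}\sum_{k\ge0}K^kN_k^{-\alpha/4}\le8|S|/L_0^2.
\end{equation}

(i) Every non-vacant site of the hull lies in a $J$-block of $y'$ or in an orphan of lower level. List these blocks. For $k<J$, group the orphans according to a nearby dyadic square of side $N_{k+1}$ that meets $\partial S$; there are $O(\nu(N_k))$ such squares. Locate the $J$-blocks relative to $v$. The type and relative position of a $k$-block take $O(L_k)$ bits, so (\ref{eq:sum}) gives the result.

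(ii) Let $\Delta_k$ be the sum of $(\mbox{bit}-\theta_k)$ over the $k$-blocks of $y'$, minus the same sum for $y$, with common blocks cancelled. The $k$-blocks inside a $(k+1)$-block with bit $i$ contribute
$$
a_k+Ki-L_k^2\theta_k=K(i-\theta_{k+1}).
$$
Hence $|\Delta_k|\le K|\Delta_{k+1}|+o_k$ for $k<J$, and $|\Delta_J|\le o_J$. By (\ref{eq:sum}), $|\Delta_k|\le|S|/L_0$ for all $k\le J$. Finally, $\Delta_0=b(y')-b(y)+\theta_0|S|$.

(iii) Let $j$ be least with $N_j\ge R$, and put $N=N_{j+1}$. By (\ref{eq:jR}), it suffices to prove the bound $O(N^2|S|)$. If $j\ge J$, then $\ell\le N$, and only $O(N^2)$ terms are nonzero.

If $j<J$, let $\Omega$ be the union of the $(j+1)$-blocks of $y$ that meet $B(v,10\ell)$. These blocks are surrounded, and the terms with $z\notin\Omega$ vanish. A $(j+1)$-block of $y'$ either meets the hull or is a block of $y$, so it lies inside or outside $\Omega$. By Lemma~\ref{lem:blocks}(i), all but $O(N^2|S|)$ sites of $\Omega$ lie in surrounded $(j+1)$-blocks of $y'$. The sum of $\phi$ over a surrounded block with bit $i$ is
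$$
N^2\mu(\phi)+(i-\theta_{j+1})(\Phi^1_{j+1}-\Phi^0_{j+1}),
$$
where $|\mu(\phi)|\le1$ and $|\Phi^1_{j+1}-\Phi^0_{j+1}|\le2N^2$. So the sums over $\Omega$ for $y'$ and $y$ differ by at most $O(N^2|S|)+2N^2|\Delta_{j+1}|=O(N^2|S|)$.
\end{proof}

\section{The capacity as a mean of local functions.}\label{sec:mean}
In this section we express $\capac(X)$ as a limit of means $\mu(f^t)$, where the $f^t$ are local functions that converge exponentially and can be evaluated quickly.

\subsection{A recursion.}
Order the set $\U$ of all slots by rank, and within a rank lexicographically. Say that $(m,z)$ lies {\em under} $(n,v)$ if $m<n$ and $|z-v|\le100\ell_n$. A set $F$ of slots is {\em closed} if it contains all slots under each of its slots. A slot of $F$ is {\em exposed} if it lies under no slot of $F$. Removing an exposed slot leaves a closed set closed. If $F$ is closed and $\sigma\in F$, then $F_\sigma=\{\sigma'\in F:\sigma'\le\sigma\}$ is closed, and $\sigma$ is exposed in it.

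A {\em history} over a configuration $y$ is a finite family of pairwise separated islands, all free in $y$, together with successive fillings of these islands in decreasing order of slots. Each island is free in the current configuration when its turn comes. If $y^*$ is the final configuration, the {\em weight} of the history is $2^{u(b(y^*)-b(y))}$. By Lemmas~\ref{lem:blocks}(ii) and~\ref{lem:decomp}, $y$ and $y^*$ determine the history.

For finite $F$, let $Z(y,F)$ be the total weight of the histories over $y$ with slots in $F$, including the empty history. For $F$ finite and closed and $\sigma=(n,v)$ exposed, put $F'=F\setminus\{\sigma\}$ and
$$
\rho(y,F,\sigma)=\log Z(y,F)-\log Z(y,F')\ge0.
$$

In a history, an island $S$ in the slot $\sigma$ may be inserted first. Indeed, the islands of equal or higher rank have hulls that are not adjacent to its hull, so their fillings commute with its filling. Those of higher rank are, because $\sigma$ is exposed, automatically separated from $S$ and still free after its insertion. For the others, these two conditions are the same. Therefore
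\begin{equation}\label{eq:rec}
\rho(y,F,\sigma)=\log\Big(1+\sum_{S,\,y'}2^{\,u(b(y')-b(y))+E}\Big),\qquad E=\log\frac{Z(y',F')}{Z(y,F')},
\end{equation}
where $S$ runs over the islands in the slot $\sigma$ that are free in $y$, and $y'$ over their fillings.

We use two expansions of $E$. Removing all the slots of $F'$ in decreasing order gives
\begin{equation}\label{eq:E1}
E=\sum_{\sigma'\in F'}\big(\rho(y',F'_{\sigma'},\sigma')-\rho(y,F'_{\sigma'},\sigma')\big).
\end{equation}
Alternatively, remove in decreasing order only the slots of
$$
H=\{(m,z)\in F':|z-v|\le100\ell_n+200\ell_m\}.
$$
If a slot of $H$ lies under a slot of $F'$, then the latter is in $H$ too, since $\ell_{m+1}\ge2\ell_m$. So each $\sigma'\in H$ is exposed in the set $F^{\sigma'}$ that remains just before its removal. For $(m,z)\in F'\setminus H$, the ball $B(z,41\ell_m)$ misses the hull of $S$. Thus $Z(y',F'\setminus H)=Z(y,F'\setminus H)$, and
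\begin{equation}\label{eq:E2}
E=\sum_{\sigma'\in H}\big(\rho(y',F^{\sigma'},\sigma')-\rho(y,F^{\sigma'},\sigma')\big).
\end{equation}

Put $\|S\|=c|S|$, $\delta_n=2^{-c2^nD^2}$ and $\delta=\sum_n\delta_n$. For rational $t\ge0$, we define an approximation $\rho^t(y,F,\sigma)$ recursively. In (\ref{eq:rec}), keep only the islands with $2\|S\|\le t$, and replace $E$ by (\ref{eq:E2}) with $\rho^{t-\|S\|}$ in place of $\rho$. If no term is kept, set $\rho^t=0$. Otherwise evaluate the resulting expression within $2^{-2t}$ by a fixed numerical routine, which returns a dyadic rational. Only finitely many slots contribute, so $\rho^t$ is defined for infinite closed $F$ as well. It commutes with translations, and vanishes when $t<2c2^nD^2$.

\begin{lemma}\label{lem:local}
There is a constant $C_1\ge1$ such that $\rho^t(y,F,(n,v))$ depends only on the restriction of $y$ to $B(v,R(t))$ and on the slots of $F$ anchored in that ball, where $R(t)=C_1(1+t)^{1/\alpha}$. For $t\ge2cD^2$, it can be computed from these data in time $2^{O(t/L_0)}$, using only blocks of side at most $R(t)$.
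\end{lemma}
\begin{proof}
A branch of the recursion involves islands $S_1,S_2,\ldots$, of ranks $n_1,n_2,\ldots$, with $\sum|S_i|\le t/c$. Consecutive anchors are within $100\ell_{n_i}+200\ell_{n_{i+1}}$ of each other, and the configuration is read within $41\ell_{n_i}$ of the $i$th anchor. By Lemma~\ref{lem:islands}, $\sum\ell_{n_i}\le(t/c)^{1/\alpha}$. This proves the first assertion.

The rank and relative position of the slot of $S_{i+1}$ can be specified in $O(\log|S_i|+\log|S_{i+1}|)$ bits, and $|S_i|\ge D^2$. By Lemmas~\ref{lem:islands} and~\ref{lem:fill}(i), a whole branch, with its fillings and its choices between $y$ and $y'$, can therefore be specified in $O(t/L_0)$ bits. So the recursion has $2^{O(t/L_0)}$ nodes.

At a node we run through all descriptions of length $O(t/L_0)$, decode them using Proposition~\ref{prop:tiles}(f), and discard invalid and repeated ones. All other work at a node is polynomial in $t$, and such factors are absorbed because $t\ge2cL_0^{20}$.
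\end{proof}

\begin{lemma}\label{lem:approx}
If $F$ is finite and closed, and $\sigma=(n,v)$ is exposed in $F$, then for all $y$ and $t\ge0$,
$$
|\rho(y,F,\sigma)-\rho^t(y,F,\sigma)|\le\delta_n2^{-t}.
$$
In particular, $0\le\rho(y,F,\sigma)\le\delta_n$.
\end{lemma}
\begin{proof}
We use induction on $|F|$. The hypothesis applies to every term of (\ref{eq:E1}) and (\ref{eq:E2}). Fix $S$ and $y'$ as in (\ref{eq:rec}), and put $\ell=\ell_n$. Let $t(x)$ be the largest integer with $R(t(x))\le x$, so that $t(x)\ge(x/C_1)^\alpha-2$.

We first show that
\begin{equation}\label{eq:Ebound}
E\le|S|/L_0.
\end{equation}
Divide the terms $\sigma'=(m,z)$ of (\ref{eq:E1}) into three groups.

{\em Terms with $|z-v|>10\ell$.} Here $y$ and $y'$ agree on $B(z,|z-v|/10)$. By Lemma~\ref{lem:local} and the hypothesis, the term is at most $2\delta_m2^{-t(|z-v|/10)}$. These bounds sum to $O(\delta)$.

{\em Terms with $|z-v|\le10\ell$ and $m\ge n$.} These contribute at most $\sum_m\delta_m(21\ell_m)^2\le1$, since $\ell_m^\alpha\le2^mD^2$.

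{\em Terms with $|z-v|\le10\ell$ and $m<n$.} Replacing $\rho$ by $\rho^{t(\ell)}$ changes their sum by at most $2\delta(21\ell)^22^{-t(\ell)}=O(\delta)$. Since $F$ is closed, $F'$ contains all slots of rank less than $n$ anchored in $B(v,100\ell)$. So for integers $0\le t\le t(\ell)$, Lemma~\ref{lem:local} gives
$$
\sum_{m<n}\rho^t(\,\cdot\,,F'_{(m,z)},(m,z))=\chi^t_z,\qquad\mbox{where }\ \chi^t=\sum_{m<n}\rho^t(\,\cdot\,,\U_{(m,0)},(m,0)).
$$
The function $\chi^t$ is local of radius $R(t)$, and $\chi^0=0$. By the hypothesis, $|\chi^t_z-\chi^{t-1}_z|\le3\delta2^{-t}$ at $y$ and at $y'$, for all $z\in B(v,10\ell)$. Truncate $\chi^t-\chi^{t-1}$ to the interval $[-3\delta2^{-t},3\delta2^{-t}]$. This does not change the values at these $z$, and at all other $z$ the values at $y$ and $y'$ coincide. By Lemma~\ref{lem:fill}(iii), the contribution of the group is at most
$$
O(\delta)+\sum_{t\ge1}3C\delta2^{-t}(L_0R(t))^8|S|=O(\delta L_0^8|S|).
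$$
As $\delta\le2^{1-cD^2}$ and $|S|\ge D^2$, this proves (\ref{eq:Ebound}).

Let $W(S)$ be the sum of the terms of (\ref{eq:rec}) that belong to $S$. By Lemma~\ref{lem:fill}(i),(ii), together with (\ref{eq:Ebound}) and (\ref{eq:cost}),
$$
W(S)\le2^{-u\theta_0|S|+(u+2)|S|/L_0}\le2^{-8\|S\|}.
$$

Suppose that $2\|S\|\le t$. We have
$$
2\sum_{(m,z)\in H}\delta_m\le2\sum_m\delta_m(\ell_n\ell_m)^2\le\ell_n^2\le2^{\|S\|}.
$$
So using $\rho^{t-\|S\|}$ in (\ref{eq:E2}) changes $E$ by at most $2^{2\|S\|-t}\le1$. Since $|2^x-1|\le|x|$ for $|x|\le1$, this changes $W(S)$ by at most $W(S)2^{2\|S\|-t}$. If instead $2\|S\|>t$, omitting $S$ causes an error within the same bound.

By Lemma~\ref{lem:islands}, the sum in (\ref{eq:rec}) therefore changes by at most
$$
2^{-t}\sum_S2^{-6\|S\|}\le2^{-t}\sum_{i\ge2^nD^2}2^{i/L_0-6ci}\le\delta_n2^{-t}/4.
$$
Its image under $x\mapsto\log(1+x)$ changes by at most twice as much. Rounding occurs only when $t\ge2c2^nD^2$, and then its error $2^{-2t}$ is at most $\delta_n2^{-t}/2$. This completes the induction.
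\end{proof}

\subsection{The capacity.}
For integers $t\ge0$, define local functions of radius $R(t)$ by
$$
\psi^t=\sum_{n\ge0}\rho^t(\,\cdot\,,\U_{(n,0)},(n,0)),\qquad f^t=ub+\psi^t.
$$
The sum is finite, and $\psi^t=0$ for $t<2cD^2$. Applying Lemma~\ref{lem:approx} to finite closed subsets of $\U_{(n,0)}$ that agree with it on a large ball, we get
\begin{equation}\label{eq:cauchy}
|\psi^{t'}-\psi^t|\le2\delta2^{-t}\qquad(t'\ge t).
\end{equation}

\begin{proposition}\label{prop:cap}
$\capac(X)=\lim_{t\to\infty}\mu(f^t)$.
\end{proposition}
\begin{proof}
The limit exists by (\ref{eq:cauchy}); call it $p$. For finite $\Omega$, let $\tau_\Omega$ equal $\tau$ on $\Omega$ and be vacant elsewhere. Let $Y(\Omega)$ be the sum of $2^{ub(y^*)}$ over the final configurations $y^*$ of all histories over $\tau_\Omega$. Then $Y(\Omega)=2^{ub(\tau_\Omega)}Z(\tau_\Omega,F)$ for every sufficiently large finite closed $F$.

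Remove the slots of $F$ in decreasing order. Those anchored outside $\Omega$ contribute nothing, so Lemmas~\ref{lem:local} and~\ref{lem:approx} give
$$
\Big|\log Y(\Omega)-\sum_{z\in\Omega}f^t_z(\tau_\Omega)\Big|\le\delta2^{-t}|\Omega|.
$$
Let $\ell=\ell_n$, with $n\to\infty$, and put
$$
Q=B(0,\ell/2),\quad Q'=B(0,\ell/2-D),\quad\Omega^+=B(0,50\ell),\quad\Omega^-=\Omega^+\setminus Q.
$$
For fixed $t$, we have $f_z^t(\tau_{\Omega^\pm})=f^t_z(\tau)$ at all but $o(\ell^2)$ sites $z$ of $\Omega^\pm$. Since $t$ is arbitrary,
\begin{equation}\label{eq:Y}
\log Y(\Omega^\pm)=p|\Omega^\pm|+o(\ell^2).
\end{equation}
Distinct histories over $\tau_{\Omega^+}$ have distinct final configurations $y^*$, and each $y^*$ has $2^{ub(y^*)}$ labelings, all of which lie in $X$. Hence $Y(\Omega^+)\le|X_{\Omega^+}|$, and $p\le\capac(X)$.

For the reverse inequality, take a pattern of $X_{Q'}$ with its labels erased. Extend it by vacancies on $Q\setminus Q'$, and by $\tau_{\Omega^-}$ outside $Q$. The vacancies in $Q$ form a union of $D$-squares, which splits into separated islands of rank at most $n$. Remove these by Lemma~\ref{lem:blocks}(ii), in increasing order of slots. The result has no vacancies in $\Omega^+$ and agrees with $\tau_{\Omega^+}$ outside $B(0,9\ell)$, so it equals $\tau_{\Omega^+}$. Thus our extended pattern is the final configuration of a history over $\tau_{\Omega^+}$, which we call the inner history.

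The inner history can be merged with any history over $\tau_{\Omega^-}$, which we call outer. An outer island of rank $m$ is more than $40\ell_m$ away from $Q$, so the union of the two families is separated. Consider the stage at which islands of rank $m$ are inserted. The inner configuration equals $\tau_{\Omega^+}$ at distances greater than $8\ell_m$ from $Q$, because its remaining insertions do not reach that far and its final state agrees with $\tau_{\Omega^+}$ outside $Q$. The outer configuration is still unchanged within $32\ell_m$ of $Q$, because its islands so far have rank at least $m$. So the two sequences of fillings do not interfere.

The merged history ends in the inner pattern on $Q$ and in the outer final configuration elsewhere. Summing over both, we obtain
$$
|X_{Q'}|\,Y(\Omega^-)\le Y(\Omega^+).
$$
By (\ref{eq:Y}), $\log|X_{Q'}|\le p|Q|+o(\ell^2)$, and so $\capac(X)\le p$.
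\end{proof}

\section{Choosing the digits.}\label{sec:digits}
We now choose the digits so that $\capac(X)=h$. Put $t_k=3\log N_{k+1}$ and
$$
G_k(\theta)=\mu_k(f^{t_k},\theta).
$$
If $t_k<2cD^2$, then $f^{t_k}=ub$. Otherwise, let $j$ be least with $N_j\ge R(t_k)$. In this case $L_0$, and hence $N_{j+2}$, is bounded by a polynomial in $t_k=O(\log N_k)$, so $j+2<k$. In both cases $G_k$ is a well-defined affine function with rational coefficients, and it can be found from $a_0,\ldots,a_{k-1}$. In the second case, one sums $f^{t_k}$ over two $(j+1)$-blocks supplied by Proposition~\ref{prop:tiles}(f), and then applies (\ref{eq:Phi}).

The digits are computed in order, by the following rule.
\begin{quote}
Find $G_k$, and a number $h'$ within $N_{k+1}^{-3}$ of $h$. Solve $G_k(\theta')=h'$, and let $a_k$ be a nearest integer to $L_k^2\theta'-K/4$. If this does not produce an integer in $[1,L_k^2/2]$ within $r_k$ steps, put $a_k=1$.
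\end{quote}
Because of the default clause, $a_0,\ldots,a_k$ are always computed in $O(r_k^2)$ steps, so Proposition~\ref{prop:tiles} applies.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By (\ref{eq:growth}) and the choice of $\kappa$, finding $h'$ takes $O(N_{k+1}^{3\kappa})=O(r_k^{1/2})$ steps. For $k=0$ we have $G_0(\theta)=u\theta$ and $0<h/u\le1/4$. So the default is not used for $a_0$, and $\theta_0\ge a_0/L_0^2\ge h/(2u)$. Thus (\ref{eq:cost}) holds, and all the preceding results apply, whatever the later digits are.

By Lemma~\ref{lem:local}, finding $G_k$ takes $N_{k+1}^{O(1/L_0)}$ times a polynomial in $\log N_{k+1}$ steps. By (\ref{eq:growth}) this is at most $r_k^{1/2}$. So the time limit is never reached.

Next we estimate the slope of $G_k$, which is $(\Phi_k^1-\Phi_k^0)/N_k^2$ for the function $f^{t_k}$. The term $ub$ contributes $uK^k$ to $\Phi_k^1-\Phi_k^0$. Write $\psi^{t_k}$ as the sum of the functions $\psi^t-\psi^{t-1}$, $1\le t\le t_k$. By (\ref{eq:jR}), (\ref{eq:cauchy}) and (\ref{eq:Phi}), the $t$th of these contributes at most $8\delta2^{-t}(L_0R(t))^8K^k$ in absolute value. The total of these bounds is at most $K^k/2$. Therefore
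\begin{equation}\label{eq:slope}
\frac{K^k}{2N_k^2}\le G_k'\le\frac{2uK^k}{N_k^2}.
\end{equation}

Let $\theta_k^*$ be the solution of $G_k(\theta_k^*)=h$, so that $\theta_0^*=h/u$. We show by induction that $\theta_k^*\in[1/8,3/8]$ for all $k\ge1$. Suppose that $k=0$, or that this holds for $k$. By (\ref{eq:slope}), the number $\theta'$ in the rule is within $L_k^{-2}/2$ of $\theta_k^*$. Hence the default is not used, and
$$
a_k=L_k^2\theta_k^*-K/4+\epsilon,\qquad|\epsilon|\le1.
$$
The number $\theta=1/4-\epsilon/K$ lies in $[3/16,5/16]$, and (\ref{eq:mu}) gives
$$
\mu_{k+1}(f^{t_k},\theta)=G_k(\theta_k^*)=h.
$$
By (\ref{eq:cauchy}), $|G_{k+1}(\theta)-h|\le2\delta2^{-t_k}\le N_{k+1}^{-3}$. By (\ref{eq:slope}), it follows that $|\theta_{k+1}^*-\theta|\le2/N_{k+1}\le1/16$. This completes the induction.

Since $\theta_k$ and $\theta_k^*$ both lie in $[0,1]$, we conclude that
$$
|\mu(f^{t_k})-h|=|G_k(\theta_k)-G_k(\theta_k^*)|\le2uK^k/N_k^2\longrightarrow0.
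$$
By Proposition~\ref{prop:cap}, $\capac(X)=h$. By Proposition~\ref{prop:SI}, $X$ is strongly irreducible and of finite type.
\end{proof}

\section{The complexity of capacities.}
The capacity of a $1$-dimensional constraint can be approximated within $2^{-n}$ in time polynomial in $n$. The first result of this section rules out any formula with this property in two dimensions, even for one fixed strongly irreducible constraint. The second bounds how far Theorem~\ref{thm:main} can be extended.

\begin{corollary}\label{cor:hard}
There is a strongly irreducible $2$-dimensional constraint of finite type whose capacity is not $(\kappa/4)$-computable.
\end{corollary}

\begin{proposition}\label{prop:upper}
If $\mathrm{FP}=\#\mathrm{P}$, then the capacity of every nonempty strongly irreducible $2$-dimensional constraint of finite type is $\lambda$-computable for some $\lambda$.
\end{proposition}

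\begin{proof}[Proof of Corollary~\ref{cor:hard}]
By the time hierarchy theorem, there is a set $I$ of positive integers such that membership of $n$ can be decided in time $O(2^{\kappa n})$ but not in time $O(2^{\kappa n/2})$. The number $h=1+\sum_{n\in I}4^{-n}$ is $\kappa$-computable. An approximation of $h$ within $2^{-2n-3}$ decides whether $n\in I$, so $h$ is not $(\kappa/4)$-computable. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
Let $X$ be such a constraint, with an integer gap $g$ and capacity $h$. Every nonempty strongly irreducible $2$-dimensional constraint of finite type contains a doubly periodic array~\cite{Ward}; fix one. Let $P_N$ be the number of arrays of $X$ that agree with it outside $[1,N]^2$. With $N$ in unary, $P_N$ is a $\#\mathrm{P}$ function. Strong irreducibility gives
$$
|X_{(N-2g)\times(N-2g)}|\le P_N\le|X_{N\times N}|.
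$$
Also $2^{hN^2}\le|X_{N\times N}|\le2^{h(N+g)^2}$, by subadditivity and by gluing squares at spacing $N+g$. Thus $N^{-2}\log P_N=h+O(1/N)$, and it suffices to compute $P_N$ for some $N=O(2^n)$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{CW} N. Calkin and H. Wilf, The number of independent sets in a grid graph, {\em SIAM J. Discrete Math.} 11 (1998).
\bibitem{Dobrushin} R. L. Dobrushin, Estimates of semi-invariants for the Ising model at low temperatures, {\em Amer. Math. Soc. Transl. Ser. 2} 177 (1996).
\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, {\em J. Comput. System Sci.} 78 (2012).
\bibitem{Gacs} P. G\'acs, Reliable cellular automata with self-organization, {\em J. Stat. Phys.} 103 (2001).
\bibitem{GK} D. Gamarnik and D. Katz, Sequential cavity method for computing free energy and surface pressure, {\em J. Stat. Phys.} 137 (2009).
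\bibitem{GS} S. Gangloff and M. Sablik, Quantified block gluing for multidimensional subshifts of finite type: aperiodicity and entropy, {\em J. Anal. Math.} 144 (2021).
\bibitem{HM} M. Hochman and T. Meyerovitch, A characterization of the entropies of multidimensional shifts of finite type, {\em Ann. of Math.} 171 (2010).
\bibitem{Lind} D. Lind, The entropies of topological Markov shifts and a related class of algebraic integers, {\em Ergodic Theory Dynam. Systems} 4 (1984).
\bibitem{LM} E. Louidor and B. Marcus, Improved lower bounds on capacities of symmetric $2$-dimensional constraints using Rayleigh quotients, arXiv (2009).
\bibitem{Miekisz} J. Mi\c{e}kisz, Stable quasicrystalline ground states, {\em J. Stat. Phys.} 88 (1997).
\bibitem{MT} J. Mi\c{e}kisz and S. Taati, Quasicrystalline Gibbs states in 4-dimensional lattice-gas models with finite-range interactions, arXiv:2512.24436.
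\bibitem{Pavlov} R. Pavlov, Approximating the hard square entropy constant with probabilistic methods, {\em Ann. Probab.} 40 (2012).
\bibitem{PS} R. Pavlov and M. Schraudner, Entropies realizable by block gluing $\ZZ^d$ shifts of finite type, {\em J. Anal. Math.} 126 (2015).
\bibitem{TV} K. Tiri and I. Verbauwhede, A logic level design methodology for a secure DPA resistant ASIC or FPGA implementation, {\em Proc. DATE} (2004).
\bibitem{Ward} T. Ward, Automorphisms of $\ZZ^d$-subshifts of finite type, {\em Indag. Math.} 5 (1994).
\bibitem{Weitz} D. Weitz, Counting independent sets up to the tree threshold, {\em Proc. STOC} (2006).
\end{thebibliography}
\end{document}
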